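# The Converse Theorem for the Spectral Bootstrap on Lie Groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** The eigenvalues and triple products of eigenfunctions on a compact locally symmetric space satisfy a system of quadratic relations, the bootstrap equations. Adve proved for $\mathrm{PSL}_2(\mathbb R)$ that every nontrivial solution with discrete spectrum comes from a compact hyperbolic orbifold. This paper proves the converse theorem for every connected Lie group: each solution is the $L^2$-space of a compact homogeneous space. The invariant measure is constructed from positive-definite functions. For simple groups it is also shown that solutions of the truncated equations converge to exact ones under a bound on the low scalar eigenfunctions. Consequently, above the bottom of the spectrum of the symmetric space, finitely many equations exclude any value of the first eigenvalue that no compact orbifold attains.

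*Key words:* spectral bootstrap; crossing equations; positive-definite functions; cocompact lattices; analytic vectors

*2020 Mathematics Subject Classification:* 22D10; 22E40; 43A35; 58J50

## 1 Introduction

A product of Laplace eigenfunctions on a compact hyperbolic manifold can be expanded again in eigenfunctions, and this places strong restrictions on the eigenvalues. The natural setting is the quotient $\Gamma\backslash G$ of a Lie group by a cocompact lattice, with its invariant probability measure $\mu$. Let $e_0=1,e_1,e_2,\dots$ be a real orthonormal basis of eigenfunctions and put $C_{ijk}=\int e_ie_je_k\,\mathrm d\mu$. The product rule for derivatives gives linear relations among these numbers. Evaluating $\int e_ie_je_ke_l\,\mathrm d\mu$ in two ways gives the *crossing equations*
$$\sum_m C_{ijm}C_{klm}=\sum_m C_{ikm}C_{jlm}.\tag{1.1}$$
Together these are the *bootstrap equations*, named after their analogue in conformal field theory.

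Bonifacio and Hinterbichler [4] used relations of this kind to bound spectral data of Einstein manifolds. Bonifacio [3] and Kravchuk, Mazáč and Pal [11] applied them to hyperbolic surfaces. The bound $\lambda_1<44.8884$ of [11] for compact oriented hyperbolic $2$-orbifolds is almost attained by the $(2,3,7)$ orbifold. The method has since been applied to spin surfaces [10] and to hyperbolic $3$-manifolds [5].

This accuracy suggests two questions. Does every solution of the equations come from a lattice? If a value of $\lambda_1$ does not occur, can this be detected from finitely many of the equations? Adve [1] answered the first question affirmatively for $G=\mathrm{PSL}_2(\mathbb R)$ and solutions with discrete spectrum. His proof uses the explicit representation theory of that group. To our knowledge the first question has remained open for the other noncompact simple groups, including $\mathrm{PSL}_2(\mathbb C)$, and the second for all of them.

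We answer the first question for every connected Lie group (Theorem 5.3). For a noncompact simple group, the nontrivial solutions correspond exactly to the conjugacy classes of cocompact lattices. This includes hyperbolic orbifolds of every dimension and locally symmetric spaces of higher rank. We answer the second question affirmatively for every noncompact simple group with finite center, for all values above the bottom of the $L^2$-spectrum of the symmetric space (Corollary 6.3).

Our use of Bochner's theorem in Section 5 follows Dunkl's construction of the orthogonality measure for vector-valued Jack polynomials [7]. He starts from an algebraically defined inner product for which commuting multiplications are isometries, and Bochner's theorem turns it into a measure on a torus. He approximates this measure with a kernel that is nonnegative because it is a square, and he identifies its regular part by means of first-order operators. In our problem the multiplications are not known to be bounded, and triple products are not even defined. We apply nonnegative kernels on $G$ first, before any measure exists, and deduce boundedness from them.

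From [1] we take the form of the axioms, the use of the $L^4$-norm defined by the four-point function, and the reduction to a Sobolev-type bound followed by Gelfand duality. The kernel comparison below is a form of Wiener's argument for Fourier series with nonnegative coefficients (see [14]). The use of Dirichlet eigenfunctions as test functions goes back to Cheng [6]; see also [8].

Section 2 gives the definitions. In Section 3 we show that the four-point function controls its own derivatives, and deduce that the matrix coefficient of a square is nonnegative. Section 4 turns this sign condition into a Sobolev inequality. The measure is constructed and identified in Section 5, and Section 6 treats the truncated equations. Appendix A contains two facts from functional analysis.

## 2 Representations and the bootstrap equations

### 2.1 Smooth vectors

Let $G$ be a connected Lie group of dimension $d$, with left Haar measure $\mathrm dg$. Fix an inner product on its Lie algebra $\mathfrak g$ and an orthonormal basis $X_1,\dots,X_d$. A *representation* is a strongly continuous orthogonal representation $\pi$ on a real Hilbert space $\mathcal H$. The elements of $\mathfrak g$ act skew-symmetrically on the space $\mathcal H^\infty$ of smooth vectors. Put
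$$\Delta=-\sum_iX_i^2,\qquad \nabla^kw=(X_{i_1}\cdots X_{i_k}w)\in\mathcal H\otimes\mathbb R^{d^k},\qquad \|w\|_{(j)}^2=\sum_{k\le j}\|\nabla^kw\|^2 .$$
We use the following standard facts. The constants do not depend on the representation.

**(a)** (Nelson [12]) The operator $\Delta$ is essentially self-adjoint, and $\mathcal H^\infty=\bigcap_j\operatorname{dom}\Delta^j$. For even $j$ the norms $\|w\|_{(j)}$ and $\|(1+\Delta)^{j/2}w\|$ are equivalent.

**(b)** For $X\in\mathfrak g$ with $|X|\le1$,
$$\|\pi(e^X)w\|_{(j)}\le C_j\|w\|_{(j)},\qquad \|\pi(e^X)w-w\|_{(j-1)}\le C_j|X|\,\|w\|_{(j)} .$$
This follows from $X_i\pi(g)=\pi(g)\operatorname{Ad}(g^{-1})X_i$.

**(c)** For $\phi\in C_c^\infty(G)$ let $\pi(\phi)=\int\phi(g)\pi(g)\,\mathrm dg$. Then $D\pi(\phi)D'$ is bounded for all $D,D'\in U(\mathfrak g)$.

Fix an even integer $N>d/2$ and write $\|w\|_\pm=\|(1+\Delta)^{\pm N/2}w\|$. Let $\mathcal H_R$ be the spectral subspace of $\Delta$ for $[0,R]$. The union of the $\mathcal H_R$ is dense in $\mathcal H^\infty$ for each norm $\|\cdot\|_{(j)}$. Define
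$$\mathcal V_n=\operatorname{span}\{X_{i_1}\cdots X_{i_k}f\colon 0\le k\le n,\ f\in\mathcal H_n\},\qquad \mathcal V=\bigcup_n\mathcal V_n .$$

By *the simple case* we mean that $\mathfrak g$ is noncompact and simple and $G$ has finite center. Let $K$ be a maximal compact subgroup, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The inner product is then a positive multiple of the Killing form, with its sign changed on $\mathfrak k$. Thus
$$\Delta=2\Delta_{\mathfrak k}-\Omega,\qquad 0\le\Delta_{\mathfrak k}\le\Delta,$$
where $\Omega$ is the Casimir operator. On $K$-invariant functions $\Delta$ is the Laplace–Beltrami operator. Let $\lambda_0$ be the bottom of its spectrum on $L^2(G/K)$. For hyperbolic $m$-space of curvature $-1$ this is $(m-1)^2/4$.

In the simple case $\mathcal H_R$ involves only finitely many $K$-types and a bounded range of $\Omega$. Hence $\mathfrak g\mathcal H_R\subset\mathcal H_{R'}$, with $R'$ depending only on $R$ and $G$, and so $\mathcal V=\bigcup_R\mathcal H_R$.

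### 2.2 Solutions

**Definition 2.1.** A *solution* of the bootstrap equations is a representation $\mathcal H$ with a symmetric bilinear product $\mathcal V\times\mathcal V\to\mathcal H^\infty$ such that

1. the $G$-invariant vectors are the multiples of a unit vector $\mathbf 1$, and $\mathbf 1f=f$;
2. $X(fh)=(Xf)h+f(Xh)$ for $X\in\mathfrak g$;
3. $\langle f_1f_2,f_3f_4\rangle=\langle f_1f_3,f_2f_4\rangle$.

By (1) and (3) the form $\langle fh,k\rangle$ is symmetric in its three arguments. In the simple case with discrete spectrum, $\mathcal V$ is the span of an eigenbasis and (3) is the system (1.1). For $\mathrm{PSL}_2(\mathbb R)$ this is the real form of the notion of multiplicative representation in [1]. We do not assume that the spectrum is discrete.

**Definition 2.2.** A *truncated solution of level $n$* is a representation with $\dim\mathcal H_n<\infty$ and a symmetric bilinear product $\mathcal V_n\times\mathcal V_n\to\mathcal H^\infty$. It must satisfy (1) and (3) on $\mathcal V_n$, and (2) for $f,h\in\mathcal V_{n-1}$.

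A truncated solution is subject to finitely many crossing equations. The sums over $m$ in (1.1) are not truncated, and no further assumption is made on the spectrum above $n$.

**Example 2.3.** Suppose $H\subset G$ is closed and $H\backslash G$ is compact with an invariant probability measure. Then $\Delta$ is elliptic on $H\backslash G$. The real space $L^2(H\backslash G)$ with pointwise multiplication is a solution, and it restricts to a truncated solution of every level.

We say that a statement holds *at high level* if it holds for all solutions and for all truncated solutions of level $n\ge n_0$. Here $n_0$ may depend only on $G$ and on the parameters named in the statement. The same restriction applies to constants, unless we say otherwise.

## 3 The four-point norm

For arrays $u=(u_a)\in\mathcal V\otimes\mathbb R^p$ and $v=(v_b)\in\mathcal V\otimes\mathbb R^q$ define
$$u\otimes v=(u_av_b)_{a,b},\qquad u\cdot v=\sum_au_av_a\ \ (p=q),\qquad |u|^2=u\cdot u,\qquad \|u\|_4=\big\||u|^2\big\|^{1/2}.$$
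For a truncated solution, read $\mathcal V_n$ for $\mathcal V$. Note that $|u|^2$ is a vector in $\mathcal H$.

**Lemma 3.1.** *The function $\|\cdot\|_4$ is a seminorm, and for any matrix $B$*
$$\|u\cdot v\|\le\|u\otimes v\|=\big\langle|u|^2,|v|^2\big\rangle^{1/2}\le\|u\|_4\|v\|_4,$$
$$\|u\otimes Bv\|\le\|B\|\,\|u\otimes v\|,\qquad \|Bv\|_4\le\|B\|\,\|v\|_4 .$$

*Proof.* Condition (3) gives $\|u_av_b\|^2=\langle u_a^2,v_b^2\rangle$ and
$$2\|u\otimes v\|^2-2\|u\cdot v\|^2=\sum_{a,b}\|u_av_b-u_bv_a\|^2 .$$
With the Cauchy–Schwarz inequality this proves the first line. The second follows from $u\otimes Bv=(I\otimes B)(u\otimes v)$ and $\|v\|_4^2=\|v\otimes v\|$. Expanding $|u+v|^2$ gives the triangle inequality. $\square$

**Definition 3.2.** For a closed $\Delta$-stable subspace $E\subset\mathcal H_R$ let
$$a_k(E)=\sup\{\|\nabla^kf\|_4\colon f\in E,\ \|f\|\le1\},\qquad\theta(E)=a_0(E),\qquad\theta_R=\theta(\mathcal H_R).$$

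These numbers are finite whenever $E$ is finite-dimensional. For general solutions they are finite by Lemma A.1.

The commutator $[\Delta,X_i]$ is a linear combination of the products $X_jX_l$. Let $\kappa\ge1$ bound the norm of the $d\times d^2$ matrix of coefficients. Moving $\Delta$ through a word of length $k$ gives
$$\Delta\nabla^kf=\nabla^k\Delta f+B_k\nabla^{k+1}f,\qquad\|B_k\|\le\kappa k .\tag{3.1}$$

The next result is an $L^4$ analogue of Nelson's analyticity estimate. Its proof uses only products of four factors.

**Theorem 3.3.** *Given $R$ and $k$, at high level*
$$a_{k+1}(E)\le\sqrt5\,\big(\sqrt R+\kappa(k+1)\big)\,a_k(E).$$

*Proof.* Let $m=\sqrt R+\kappa(k+1)$ and $f\in E$ with $\|f\|\le1$. For $j\in\{k,k+1\}$ put
$$u=\nabla^jf,\qquad a=a_j(E)^2,\qquad P=\|u\otimes\nabla u\|,\qquad Q=\big\|\nabla|u|^2\big\| .$$
We have $\Delta f\in E$ and $\|\Delta f\|\le R$. So (3.1) and Lemma 3.1 give $\|u\cdot\Delta u\|\le m^2a+mP$. By the product rule,
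$$|\nabla u|^2=u\cdot\Delta u-\tfrac12\Delta|u|^2 .\tag{3.2}$$
Taking the inner product with $|u|^2$ yields
$$P^2+\tfrac12Q^2=\big\langle u\cdot\Delta u,|u|^2\big\rangle\le m^2a^2+maP .$$
Thus $P\le2ma$ and $\frac12Q^2\le\frac54m^2a^2$. In particular
$$Q\le2ma,\qquad\|u\cdot\Delta u\|\le3m^2a .\tag{3.3}$$

Now take $u=\nabla^kf$, $v=\nabla^{k+1}f$, $a=a_k(E)^2$ and $b=a_{k+1}(E)^2$. Pair (3.2) with $|v|^2$ and apply (3.3) to both $u$ and $v$:
$$\|v\|_4^4=\big\langle u\cdot\Delta u,|v|^2\big\rangle-\tfrac12\big\langle\nabla|u|^2,\nabla|v|^2\big\rangle\le3m^2ab+2m^2ab .$$
The supremum over $f$ gives $b^2\le5m^2ab$. $\square$

Since $\sqrt5<3$, iteration gives
$$a_k(E)\le C_R(3\kappa)^kk!\,\theta(E)\tag{3.4}$$
at high level, with $C_R$ independent of $k$. The product rule and Lemma 3.1 then give, after enlarging $C_R$,
$$\|f^2\|_+\le C_R\,\theta(E)^2\qquad(f\in E,\ \|f\|=1).\tag{3.5}$$

For $\nu\in\mathcal H$ define the positive-definite function
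$$F_\nu(g)=\langle\pi(g)\nu,\nu\rangle .$$
If $\nu$ were a nonnegative function on a $G$-space, then $F_\nu$ would be nonnegative. We now recover this property from the equations.

**Theorem 3.4.** *Let $R,\varepsilon>0$ and let $\Sigma\subset G$ be compact. At high level,*
$$F_{f^2}(g)\ge-\varepsilon\,\theta_R^4\qquad(f\in\mathcal H_R,\ \|f\|=1,\ g\in\Sigma).$$

*Proof.* Let $|X|\le1/(12\kappa)$. Let $h=Df$, where $D$ is a combination of words of length at most $j$ in the $X_i$, with coefficients bounded by $L$. Then $X^kh$ is a sum of linear functionals applied to $\nabla^kf,\dots,\nabla^{k+j}f$. By Lemma 3.1 and (3.4),
$$\|X^kh\|_4\le C\theta_R\,4^{-k}(k+j)!\le C'\theta_R\,2^{-k}k!,$$
where $C'$ depends only on $G,R,j,L$.

Put $S_l=\sum_{k\le l}X^k/k!$ and compare both $\pi(e^X)h^2$ and $(S_lh)^2$ with $S_l(h^2)$. By Taylor's formula and the product rule, the first difference has norm at most
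$$\frac{\|X^{l+1}(h^2)\|}{(l+1)!}\le C'^2\theta_R^2\,(l+2)2^{-l-1}.$$
The second difference is the sum of the terms $(X^ih)(X^kh)/(i!\,k!)$ with $i,k\le l<i+k$. Its norm is at most $C'^2\theta_R^2\sum_{s>l}(s+1)2^{-s}$. Therefore
$$\big\|\pi(e^X)h^2-(S_lh)^2\big\|\le2C'^2\theta_R^2\,(l+3)2^{-l}.\tag{3.6}$$

Since $G$ is connected, there is an integer $p$ such that every $g\in\Sigma$ is a product of $p$ exponentials of the permitted size. Apply (3.6) $p$ times, starting with $h=f$ and replacing $h$ by $S_lh$ at each step. Choose each $l$ so that the error is at most $\varepsilon\theta_R^2/p$. These choices depend only on $G,R,\varepsilon,p$, so a bounded number of derivatives is used.

We obtain $h$ with $\|\pi(g)f^2-h^2\|\le\varepsilon\theta_R^2$. Finally $\|f^2\|\le\theta_R^2$, and $\langle h^2,f^2\rangle=\|hf\|^2\ge0$ by (3). $\square$

## 4 Nonnegative kernels

The first two results of this section concern arbitrary representations. Let $\phi\ge0$ be bounded with compact support. By left invariance of $\mathrm dg$,
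$$\|\pi(\phi)\nu\|^2=\int_G\Phi(k)F_\nu(k)\,\mathrm dk,\qquad\Phi(k)=\int_G\phi(g)\phi(gk)\,\mathrm dg\ge0 .\tag{4.1}$$
Where $F_\nu\ge0$, a pointwise inequality between two such kernels gives an inequality between the corresponding norms.

**Theorem 4.1.** *Let $\phi\in C_c^\infty(G)$ be nonnegative and nonzero, and put $\Sigma=(\operatorname{supp}\phi)^{-1}\operatorname{supp}\phi$. There is a constant $C$ such that $F_\nu\ge0$ on $\Sigma$ implies*
$$\|\nu\|_-\le C\|\pi(\phi)\nu\| .$$

*Proof.* The kernel $\Phi$ is supported in $\Sigma$ and is bounded below by a positive constant near the identity. Let $T_r$ be the average of $\pi(g)$ over $\exp\{|X|\le r\}$. For small $r$ the corresponding kernel in (4.1) is supported near the identity and is $O(r^{-d})$. It is therefore at most $Cr^{-d}\Phi$, and
$$\|T_r\nu\|\le Cr^{-d/2}\|\pi(\phi)\nu\| .\tag{4.2}$$

Let $r_k=\delta^{k+1}$ for a small $\delta>0$. For $w\in\mathcal H^\infty$ define $w_0=w$ and $w_{k+1}=(1-T_{r_k}^*)w_k$. By fact (b) there is a constant $C_1$, independent of $\delta$, such that for $j\le N$
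$$\|w_{k+1}\|_{(j)}\le C_1\|w_k\|_{(j)},\qquad\|w_{k+1}\|_{(j-1)}\le C_1r_k\|w_k\|_{(j)} .$$
Using the second estimate in the last $N$ steps and the first in the others, we get
$$\|w_k\|\le C_1^k\,\delta^{N(k-N)}\|w\|_{(N)} .$$
This also holds for $k<N$, by the first estimate alone.

Choose $\delta$ so small that (4.2) holds for $r\le\delta$ and $C_1\delta^{N-d/2}<1$. Then $w_k\to0$, so $w=\sum_kT_{r_k}^*w_k$. Hence
$$|\langle\nu,w\rangle|\le\sum_k\|T_{r_k}\nu\|\,\|w_k\|\le C'\|\pi(\phi)\nu\|\,\|w\|_{(N)} .$$
The theorem follows from fact (a) by duality. $\square$

Write $\Pi_E$ for the orthogonal projection onto a closed subspace $E$.

**Corollary 4.2.** *In each of the following situations there are a compact set $\Sigma$ and a constant $C$ such that $F_\nu\ge0$ on $\Sigma$ implies $\|\nu\|_-\le C\|\Pi_E\nu\|$:*

(i) *$G$ is arbitrary, $\Lambda$ is a sufficiently large number depending only on $G$, and $E=\mathcal H_\Lambda$;*

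(ii) *we are in the simple case, $\Lambda$ is any number greater than $\lambda_0$, and $E=\mathcal H_\Lambda\cap\mathcal H^K$.*

*Proof.* (i) Fix any $\phi$ as in Theorem 4.1. By that theorem and fact (c),
$$\|\nu\|_-\le C\big\|(1+\Delta)^{-N/2-1}\nu\big\|\le C\|\Pi_E\nu\|+C\Lambda^{-1}\|\nu\|_- ,$$
with $C$ independent of $\Lambda$. Take $\Lambda\ge2C$.

(ii) The first Dirichlet eigenvalue of a ball in $K\backslash G$ tends to $\lambda_0$ as the radius increases. Choose a ball with eigenvalue $\lambda<\Lambda$, and extend its positive eigenfunction by zero to a function $\phi_0$. Green's formula gives $\Delta\phi_0\le\lambda\phi_0$ as distributions.

Convolve $\phi_0$ on the right with a nonzero, nonnegative, bi-$K$-invariant function in $C_c^\infty(G)$. The result is a nonzero bi-$K$-invariant $\phi\in C_c^\infty(G)$ with $\phi\ge0$ and $\Delta\phi\le\lambda\phi$. Here $\Delta$ acts through the left regular representation.

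Put $\eta=\pi(\phi)\nu\in\mathcal H^K$. If $F_\nu\ge0$ on the set $\Sigma$ of Theorem 4.1, then
$$\langle(\lambda-\Delta)\eta,\eta\rangle=\iint(\lambda\phi-\Delta\phi)(g')\,\phi(g)\,F_\nu(g^{-1}g')\,\mathrm dg\,\mathrm dg'\ge0 .$$
It follows that $\Lambda\|\eta-\Pi_E\eta\|^2\le\lambda\|\eta\|^2$, that is,
$$(1-\lambda/\Lambda)\|\eta\|^2\le\|\Pi_E\eta\|^2 .$$
The operator $\pi(\phi)$ commutes with $\Omega$, maps into $\mathcal H^K$ and vanishes on $(\mathcal H^K)^\perp$. So it commutes with $\Pi_E$, and $\|\Pi_E\eta\|\le\|\phi\|_{L^1}\|\Pi_E\nu\|$. Now apply Theorem 4.1. $\square$

We return to the bootstrap equations. The following is the main estimate. Its constant does not depend on $R$.

**Theorem 4.3.** *Let $\Lambda$ and $E$ be as in either part of Corollary 4.2. There is a constant $C$, depending only on $G$ and $\Lambda$, with the following property. Given $R,\varepsilon>0$, at high level,*
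$$\|f^2\|_-\le C\big(\theta(E)^2+\varepsilon\,\theta_R^2\big)\qquad(f\in\mathcal H_R,\ \|f\|=1).$$

*Proof.* Put $c=\varepsilon\theta_R^2$ and $\nu=f^2+c\mathbf 1$. Since $\langle f^2,\mathbf 1\rangle=1$, we have $F_\nu=F_{f^2}+2c+c^2$. At high level this is nonnegative on $\Sigma$, by Theorem 3.4 with $\varepsilon^2$ in place of $\varepsilon$. Corollary 4.2 gives
$$\|f^2\|_-\le C_1\|\Pi_Ef^2\|+(C_1+1)c .$$
For a unit vector $\psi\in E$, condition (3) and (3.5) give
$$\langle f^2,\psi\rangle^2=\langle f,f\psi\rangle^2\le\|f\psi\|^2=\langle f^2,\psi^2\rangle\le C_\Lambda\,\theta(E)^2\,\|f^2\|_- .$$
Thus
$$\|f^2\|_-\le C_1C_\Lambda^{1/2}\,\theta(E)\,\|f^2\|_-^{1/2}+(C_1+1)c ,$$
and the claim follows. $\square$

## 5 The measure

Throughout this section $\mathcal H$ is a solution, and constants may depend on it. Apply Theorem 4.3 in situation (i) and let $\varepsilon\to0$. This gives a constant $C_0$ such that
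$$\|f^2\|_-\le C_0\|f\|^2\qquad\Big(f\in\bigcup_R\mathcal H_R\Big).\tag{5.1}$$

**Proposition 5.1.** *The product extends to a continuous, commutative and associative product on $\mathcal H^\infty$, on which $G$ acts by automorphisms. Multiplication by $w\in\mathcal H^\infty$ extends to a bounded self-adjoint operator $M_w$ on $\mathcal H$, and $\|M_w\|\le C_0\|w\|_+$.*

*Proof.* Let $w\in\mathcal V$. By (5.1) and polarization,
$$|\langle wf,h\rangle|=|\langle w,fh\rangle|\le C_0\|w\|_+\|f\|\,\|h\|\qquad\Big(f,h\in\bigcup_R\mathcal H_R\Big).$$
This defines $M_w$. The symmetry of the trilinear form shows that $M_wf=wf$ for all $f\in\mathcal V$. Condition (3) says that
$$\langle M_vf,M_wh\rangle=\langle M_wf,M_vh\rangle ,$$
so the operators commute. By continuity $M_w$ is defined for all $w\in\mathcal H^\infty$. These operators still commute, and $M_vw=M_wv$.

For $v,w\in\mathcal V$ the product rule gives
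$$\|vw\|_{(j)}\le C_j\|v\|_{(j+N)}\|w\|_{(j)} .$$
By density, $vw:=M_vw$ is a continuous product on $\mathcal H^\infty$ satisfying (2). It is associative because
$$(vw)h=M_hM_vw=M_vM_hw=v(wh).$$
Finally, $\pi(e^{-tX})\big[(\pi(e^{tX})v)(\pi(e^{tX})w)\big]$ has derivative zero in $t$. Since $G$ is connected, it acts by automorphisms. $\square$

Commuting isometries are now available, and we can apply Bochner's theorem.

**Proposition 5.2.** *There are a compact Hausdorff space $Y$, a continuous right action of $G$ on $Y$, and an invariant Radon probability measure $\mu$ of full support, such that $\mathcal H=L^2(Y,\mu)$ as representations. Under this identification $\mathcal H^\infty$ is a dense subalgebra of $C(Y)$, and*
$$\sup_Y|w|\le C_0\|w\|_+ .\tag{5.2}$$

*Proof.* Let $I=\{w\in\mathcal V\colon\|M_w\|\le1\}$. The operators $x_w=\exp(\mathrm iM_w)$, $w\in I$, are commuting unitaries on $\mathcal H_{\mathbb C}$. So $\alpha\mapsto\langle\mathbf 1,x^\alpha\mathbf 1\rangle$ is a positive-definite function on the free abelian group with basis $I$. By Bochner's theorem [13, Section 1.4.3] it is the Fourier–Stieltjes transform of a Radon probability measure $\mu$ on the torus $\mathbb T^I$. Let $Y$ be the support of $\mu$.

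The map $p\mapsto p(x)\mathbf 1$ on trigonometric polynomials extends to an isometry from the complex space $L^2(\mu)$ into $\mathcal H_{\mathbb C}$. Its range is stable under $x_w^{\pm1}$, hence under $M_w=\arg x_w$. The range therefore contains every $w=M_w\mathbf 1$, and the isometry is onto.

The coordinate $y_w$ satisfies $|\arg y_w|\le1$ on $Y$. The vector $w$ corresponds to the real continuous function $\arg y_w$, and $M_w$ corresponds to multiplication by it. These functions separate points, and the norm of a multiplication operator is the supremum norm. Proposition 5.1 and the Stone–Weierstrass theorem now give (5.2) and the density of $\mathcal H^\infty$ in $C(Y)$.

The identity $M_{\pi(g)w}=\pi(g)M_w\pi(g)^{-1}$ shows that $\pi(g)$ extends to an isometric automorphism of $C(Y)$. By (5.2) the orbit maps are continuous in the supremum norm. Gelfand duality gives a continuous action with $(\pi(g)w)(y)=w(yg)$. The measure is invariant because $\int w\,\mathrm d\mu=\langle w,\mathbf 1\rangle$. $\square$

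**Theorem 5.3.** *Let $G$ be a connected Lie group. Every solution of the bootstrap equations is isomorphic to $L^2(H\backslash G)$ with pointwise multiplication. Here $H$ is a closed subgroup such that $H\backslash G$ is compact and has an invariant probability measure, and $H$ is unique up to conjugacy. In particular, the spectrum of $\Delta$ is discrete.*

*Proof.* Take $y\in Y$ and a nonnegative $\phi\in C_c^\infty(G)$ of integral $1$. By (5.2) and fact (c),
$$\Big|\int_G\phi(g)\,w(yg)\,\mathrm dg\Big|=|(\pi(\phi)w)(y)|\le C\|w\|_{L^2(\mu)}\qquad(w\in\mathcal H^\infty).$$
Thus the image of $\phi\,\mathrm dg$ under $g\mapsto yg$ is absolutely continuous with respect to $\mu$. So the $\sigma$-compact orbit $yG$ has positive measure. Its indicator function is an invariant vector, and (1) forces $\mu(yG)=1$.

This holds for every $y$, so there is only one orbit. Let $H$ be the stabilizer of a point. Since $G$ is $\sigma$-compact and $Y$ is compact, the orbit map induces a homeomorphism $H\backslash G\to Y$.

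The $G$-space $Y$ is the spectrum of the algebra generated by the operators $M_w$. It is therefore determined by the solution, and this determines $H$ up to conjugacy. $\square$

**Corollary 5.4.** *Suppose $G$ is semisimple without compact factors, and no nonzero element of $\mathfrak g$ acts as zero on the solution $\mathcal H$. Then $\mathcal H\cong L^2(\Gamma\backslash G)$ for a cocompact lattice $\Gamma$. In the simple case this applies to every solution other than $\mathbb R\mathbf 1$.*

*Proof.* We use Borel's density theorem [2, 9]. For such a group $G$, it states that a closed subgroup $H$ of finite invariant covolume has the same invariant subspaces as $G$ in every finite-dimensional representation. Hence the Lie algebra of $H$ is an ideal. It acts as zero on $L^2(H\backslash G)$, so it is zero.

In the simple case the elements acting as zero form an ideal, which is either $0$ or $\mathfrak g$. $\square$

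## 6 The truncated equations

In this section we are in the simple case. Fix $\Lambda>\lambda_0$ and put $E=\mathcal H_\Lambda\cap\mathcal H^K$. Let $\lambda_1(\mathcal H)$ be the bottom of the spectrum of $\Delta$ on the orthogonal complement of $\mathbf 1$ in $\mathcal H^K$. For $L^2(\Gamma\backslash G)$ this is the first nonzero eigenvalue of the orbifold $\Gamma\backslash G/K$.

The low scalar eigenfunctions control all the others.

**Proposition 6.1.** *Given $R$ and $\Lambda$, there is a constant $C$ such that $\theta_R\le C\theta(E)$ at high level.*

*Proof.* For a unit vector $f\in\mathcal H_R$, Theorem 4.3 and (3.5) give
$$\|f\|_4^4\le\|f^2\|_-\|f^2\|_+\le C\,C_R\big(\theta(E)^2+\varepsilon\theta_R^2\big)\theta_R^2 .$$
Choose $\varepsilon=1/(2CC_R)$ and take the supremum over $f$. $\square$

For a truncated solution of level $n$, choose an orthonormal eigenbasis $e_0=\mathbf 1,e_1,\dots$ of $\mathcal H_n$, ordered by increasing eigenvalue. Choose each $e_j$ either in $\mathcal H^K$ or orthogonal to it. The *spectral data* consist of the eigenvalues, the record of which $e_j$ lie in $\mathcal H^K$, and the numbers $\langle X_ae_i,e_j\rangle$ and $\langle e_ie_j,e_k\rangle$.

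**Theorem 6.2.** *Let $\mathcal H^{(n)}$ be truncated solutions whose levels tend to infinity. Suppose that the numbers $\lambda_1(\mathcal H^{(n)})$ lie in a compact subset of $(0,\infty)$ and that the numbers $\theta(E^{(n)})$ are bounded. Then there are a cocompact lattice $\Gamma$ and a subsequence along which the spectral data converge, entry by entry, to those of an orthonormal eigenbasis of $L^2(\Gamma\backslash G)$.*

*Proof.* Fix a free ultrafilter. Form the representation $\mathcal H$ and its subspaces $\mathcal K_R$ as in Lemma A.2. Then $\mathcal V=\bigcup_R\mathcal K_R$.

Let $(f_n)$ and $(h_n)$ represent elements of $\mathcal K_R$. By Lemma 3.1 and Proposition 6.1,
$$\|f_nh_n\|\le C\|f_n\|\,\|h_n\|$$
for large $n$, with $C$ independent of $n$. So the class of $(f_nh_n)$ is well defined. By the product rule and (3.4), each norm $\|f_nh_n\|_{(j)}$ is bounded for large $n$. The class is therefore a smooth vector of $\mathcal H$. Conditions (2) and (3) and the identity $\mathbf 1f=f$ pass to the limit.

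Since $K$ is compact and connected, there is $c_K>0$ such that $\Delta\ge\Delta_{\mathfrak k}\ge c_K$ on the orthogonal complement of the $K$-invariants in any representation. With the lower bound on $\lambda_1$, this gives a uniform positive lower bound for $\Delta$ on $\mathbf 1^\perp$. So (1) holds and $\mathcal H$ is a solution.

The upper bound on $\lambda_1$ shows that $\mathcal H\ne\mathbb R\mathbf 1$. By Corollary 5.4, $\mathcal H\cong L^2(\Gamma\backslash G)$ for a cocompact lattice $\Gamma$.

Now $\dim\mathcal K_R$ is the limit of $\dim\mathcal H^{(n)}_R$ along the ultrafilter. It is finite for each $R$ and tends to infinity with $R$. Hence the classes of the sequences $(e_j^{(n)})_n$ form an orthonormal eigenbasis of $\mathcal H$.

Membership in $\mathcal H^K$ is preserved in the limit, because $\langle\Delta_{\mathfrak k}e_j^{(n)},e_j^{(n)}\rangle$ is either $0$ or at least $c_K$. All the spectral data thus converge along the ultrafilter. There are countably many of them, so they converge along a subsequence. $\square$

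**Corollary 6.3.** *Let $J\subset(\lambda_0,\infty)$ be compact. Exactly one of the following holds:*

(i) *some cocompact lattice $\Gamma\subset G$ has $\lambda_1(\Gamma\backslash G/K)\in J$;*

(ii) *for some $n$, no truncated solution of level $n$ has $\lambda_1\in J$.*

*Proof.* By Example 2.3 the two statements are incompatible. Suppose (ii) fails, and choose a truncated solution of each level with $\lambda_1\in J$. Take $\lambda_0<\Lambda<\min J$. Then $E=\mathbb R\mathbf 1$ and $\theta(E)=1$ for all of them. Theorem 6.2 gives (i). $\square$

Thus, above $\lambda_0$, the sets of values of $\lambda_1$ allowed at level $n$ decrease to exactly the set of values attained by compact orbifolds. For compact oriented hyperbolic $3$-orbifolds this holds on all of $(1,\infty)$.

Two matters are left open. The compactness argument gives no bound for the level $n$ in Corollary 6.3. Also, Definition 2.1 does not cover noncompact quotients of finite volume, where a product of two vectors of $\mathcal H_R$ need not be square integrable.

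## A Appendix

### A.1 Continuity of the product

**Lemma A.1.** *For a solution, $a_k(\mathcal H_R)<\infty$ for all $k$ and $R$.*

*Proof.* Fix $D\in U(\mathfrak g)$. It is bounded on $\mathcal H_R$ by fact (a). For $h\in\mathcal H_R$ and $v\in\mathcal V$ the expression
$$\langle(Df)(Dh),v\rangle=\langle Df,(Dh)v\rangle$$
is continuous in $f\in\mathcal H_R$. Since $\mathcal V$ is dense, the map $f\mapsto(Df)(Dh)$ has closed graph and is bounded.

So the symmetric bilinear map $(f,h)\mapsto(Df)(Dh)$ is separately continuous on $\mathcal H_R$. By the uniform boundedness principle it is bounded. Apply this to each word $D$ of length $k$. $\square$

### A.2 Limits of representations

Let $\mathcal H^{(n)}$ be representations, and fix a free ultrafilter on the positive integers. The Hilbert ultraproduct consists of the bounded sequences $(w_n)$, modulo those whose norms tend to zero along the ultrafilter. Let $\mathcal K_R$ be the closed subspace represented by sequences with $w_n\in\mathcal H^{(n)}_R$. Let $\mathcal H$ be the closure of $\bigcup_R\mathcal K_R$.

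**Lemma A.2.** *The termwise action of $G$ makes $\mathcal H$ a representation. If each norm $\|w_n\|_{(j)}$ is bounded for large $n$, then $(w_n)$ represents a smooth vector of $\mathcal H$, and $\mathfrak g$ acts on it termwise. Furthermore $\mathcal K_R\subset\mathcal H_R\subset\mathcal K_{R+1}$.*

*Proof.* The distance from a smooth vector $w$ to the spectral subspace for $[0,R]$ is at most $R^{-1/2}\|w\|_{(1)}$. Thus the sequences bounded in $\|\cdot\|_{(1)}$ represent a dense subspace of $\mathcal H$. By fact (b), this subspace is $G$-stable and its orbit maps are continuous.

The inequality
$$\|\pi(e^{tX})w-w-tXw\|\le\tfrac12t^2\|X^2w\|$$
shows that derivatives can be taken termwise. A sequence bounded in all the norms therefore represents a vector in the domain of every power of $\Delta$. This vector is smooth by fact (a).

In particular $\Delta$ acts termwise on each $\mathcal K_R$, where $0\le\Delta\le R$. For $R'>R+1$ we have $\Delta\ge R+1$ on the orthogonal complement of $\mathcal K_{R+1}$ in $\mathcal K_{R'}$. The two inclusions follow. $\square$
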